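\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Meromorphic continuation of uniform zeta functions]{Meromorphic continuation of uniform zeta functions of nilpotent groups and Lie rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
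We prove the conjecture of du Sautoy and Woodward that an Euler product $\prod_p W(p,p^{-s})$, where $W$ is an integral polynomial with $W(X,0)=1$, is meromorphic on $\C$ only when $W$ is a product of cyclotomic factors. In every other case we determine the largest half-plane of meromorphy. The results extend to number fields and to factors depending on a Frobenius class. Consequently, a finitely uniform subgroup, normal, or pro-isomorphic zeta function of a nilpotent group is meromorphic on $\C$ exactly when, up to finitely many Euler factors, it is a finite product of translates of Artin $L$-functions and their inverses. No hypothesis on zeros of $L$-functions is needed.
\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a $\mathcal{T}$-group, that is, a finitely generated torsion-free nilpotent group. Grunewald, Segal, and Smith~\cite{GSS} introduced the Dirichlet series
\[
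\zeta_H^{\ast}(s)=\sum_{H'}[H:H']^{-s},\qquad \ast\in\{\leq,\vartriangleleft,\wedge\}.
\]
Here $H'$ runs, respectively, over all subgroups of finite index, over the normal ones, or over those whose profinite completion is isomorphic to that of $H$. There are analogous series for Lie lattices over $\Z$. Each of them is an Euler product of rational functions in $p^{-s}$.

These series were modelled on the Dedekind zeta function $\zeta_K$, and a basic problem is to decide when they share its continuation to the whole plane. For free abelian groups and for the Heisenberg group they do, because the local factors break up into binomials $1-p^{a-bs}$. In most other computed examples there is a numerator that does not break up in this way. We show that such a numerator always prevents continuation, and we locate the obstruction.

\subsection{Uniform Euler products}
Berman, Glazer, and Schein~\cite[Theorem~1.1]{BGS} showed, for seven types of nilpotent Lie lattices $\cL$ and all number fields $K$, that
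\[
\zeta^\wedge_{\cL\otimes\cO_K}(s)=\prod_{\p}W_{\cL,d}(q_\p,q_\p^{-s}).
\]
Here $d=[K:\Q]$, the product is over the primes of $K$, and $q_\p$ is the norm of $\p$. They write some of these products in terms of $\zeta_K$, and they raise the question of meromorphic continuation in~\cite[\S1.5]{BGS}. The denominator of the rational function $W_{\cL,d}$ is a product of binomials $1-X^aY^b$, which contribute translates of $\zeta_K$. The question is therefore one about polynomials.

Call a polynomial in $\C[X^{\pm1},Y]$ \emph{cyclotomic} if it is a product of binomials $1-\omega X^aY^b$, where $\omega$ is a root of unity, $a\in\Z$, and $b\in\N$. Given $W\in\C[X^{\pm1},Y]$ with $W(X,0)=1$, let $W^\flat$ be the quotient of $W$ by its largest cyclotomic factor, and set
\[
\beta(W)=\max\{a/b : b\geq1\text{ and } X^aY^b \text{ occurs in } W^\flat\}.
\]
Thus $\beta(W)=-\infty$ exactly when $W$ is cyclotomic. A function on the half-plane $\re s>\beta$ is said to be \emph{meromorphic at $\beta$} if it extends meromorphically to a disc centered at $\beta$.

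\begin{thm}\label{thm:uniform}
Let $K$ be a number field, let $W\in\Z[X^{\pm1},Y]$ satisfy $W(X,0)=1$, and put $Z(s)=\prod_\p W(q_\p,q_\p^{-s})$.
\begin{enumerate}
\item If $W$ is cyclotomic, then $Z$ is a finite product of functions $\zeta_K(bs-a)^{\pm1}$.
\item Otherwise $Z$ extends meromorphically to $\re s>\beta(W)$ and is not meromorphic at $\beta(W)$.
\end{enumerate}
In particular, $Z$ is meromorphic on $\C$ if and only if $W$ is cyclotomic.
\end{thm}

For $K=\Q$ the last assertion is the conjecture of du Sautoy and Woodward~\cite[Conjecture~1.11]{dSW}, also called the conjecture of Rudnick and du Sautoy~\cite{Del}. Part~(1) and the continuation to $\re s>\beta(W)$ are standard. The new assertion is that the point $\beta(W)$ is always singular.

\subsection{Finite uniformity}
Local factors of zeta functions of groups often depend on how $p$ decomposes in some number field, so we work in greater generality. Let $G$ be the Galois group of a finite Galois extension of $\Q$, and let $R(G)$ be its ring of virtual characters. A \emph{Frobenian polynomial} is an element $W\in R(G)[X^{\pm1},Y]$ with $W(X,0)=1$. Evaluating its coefficients at $g\in G$ gives a complex polynomial $W_g$. We write $W_p$ when $g$ is a Frobenius element at the unramified prime $p$. Set
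\[
Z_W(s)=\prod_{p\text{ unramified}}W_p(p,p^{-s}),\qquad \beta(W)=\max_{g\in G}\beta(W_g).
\]
We say that an Euler product is \emph{of Artin type} if it agrees, up to finitely many Euler factors, with a finite product of Artin $L$-functions $L(bs-a,\kappa)$, where $a\in\Z$, $b\in\N$, and $\kappa$ is a virtual character. These $L$-functions are meromorphic on $\C$ by Brauer's theorem.

\begin{thm}\label{thm:frobenian}
Let $W$ be a Frobenian polynomial. If $\beta(W)=-\infty$, then $Z_W$ is of Artin type. Otherwise $Z_W$ extends meromorphically to $\re s>\beta(W)$ and is not meromorphic at $\beta(W)$.
\end{thm}

Recall that a zeta function is \emph{finitely uniform} if there are $W_1,\dots,W_r\in\Q(X,Y)$ such that, for almost all $p$, its factor at $p$ is one of the $W_j(p,p^{-s})$. Nothing is assumed about the set of primes belonging to each $j$.

\begin{thm}\label{thm:groups}
Let $H$ be a $\mathcal{T}$-group or a Lie lattice, let $\ast\in\{\leq,\vartriangleleft,\wedge\}$, and suppose that $\zeta_H^\ast$ is finitely uniform. Then exactly one of the following holds.
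\begin{enumerate}
\item The function $\zeta^\ast_H$ is of Artin type, and hence meromorphic on $\C$.
\item There is $\beta\in\Q$ such that $\zeta^\ast_H$ extends meromorphically to $\re s>\beta$ and is not meromorphic at $\beta$.
\end{enumerate}
\end{thm}

\subsection{Natural boundaries}
Estermann~\cite{Est} proved that $\prod_pW(p^{-s})$, for $W\in1+Y\Z[Y]$, has the imaginary axis as a natural boundary unless $W$ is cyclotomic. This was extended to analytic $W$ by Dahlquist~\cite{Dah}, and to coefficients in rings of virtual characters by Kurokawa~\cite{Kur} and Moroz~\cite{Mor}. Versions in several independent complex variables are due to Bhowmik, Essouabri, and Lichtin~\cite{BEL} and to Delabarre~\cite{Del}.

For $\prod_pW(p,p^{-s})$, the closest earlier results are those of du Sautoy and Woodward~\cite[Chapter~5]{dSW} and of Bhowmik and Schlage-Puchta~\cite{BSP}. The former obtain a natural boundary when the leading ghost of $W$, in the sense of~\cite{dSG2}, is not cyclotomic. They also treat further cases, some under the Riemann hypothesis. The latter divide the polynomials into five classes and leave one class open.

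These results find zeros or poles in $\re s>\beta$ that accumulate on the boundary, and in general there are none to find. For example, take $W=1+Y+X^4Y^2$, so that $\beta=2$. All zeros of the local factors lie on the line $\re s=2$. To the right of it, $Z(s)$ is $\zeta(2s-4)/\zeta(4s-8)$ times a holomorphic function without zeros. Our proof covers such cases because it looks at the asymptotic expansion of $Z'/Z$ at $\beta$.

A stronger form of the conjecture, stated in~\cite{BSP}, predicts that every point of the line $\re s=\beta$ is singular. We do not prove this stronger form.

\subsection{Overview}
Put $w=s-\beta$. After standard reductions, the factor at $p$ is a product of terms $1-\lambda(p^{-1/n})p^{-w}$, where each $\lambda$ is holomorphic near $0$ and $\lambda(0)$ is zero or a root of unity. At least one $\lambda$ with $\lambda(0)\neq0$ is not constant. We suppose that $Z_W$ is meromorphic at $w=0$ and compute the Mellin transform of its logarithmic derivative along a ray, by the method of harmonic sums~\cite{FGD}.

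If some non-constant $\lambda$ has $\lambda(0)=1$, then the transform contains the series $\sum_p(p^{\gamma}\log p)^{-u}$ for some $\gamma>0$. This has a singularity that is not a pole, which is a contradiction. Otherwise the residues of the transform give the Taylor coefficients at $w=0$. The Borel transform of a convergent Taylor series is entire. We show that in our case it is built from Dirichlet series over primes, and that their poles cannot all cancel. This last step is a problem in one variable, of the kind solved by Landau and Walfisz~\cite{LW} and by Estermann.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the reductions and a lemma on series over primes. The Mellin transform is computed in Section~\ref{sec:mellin}, and Theorem~\ref{thm:frobenian} is proved in Section~\ref{sec:singular}. In Section~\ref{sec:groups} we deduce Theorems~\ref{thm:uniform} and~\ref{thm:groups} and work out two examples from~\cite{BGS}.

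\subsection{Notation}
We write $\N=\{1,2,\dots\}$, and $\mu$ is the M\"obius function. If $\chi$ is a complex class function on $G$, then $\chi(p)$ is its value at a Frobenius element at $p$, and $(\psi^k\chi)(g)=\chi(g^k)$. Other objects depending on a conjugacy class are indexed by primes in the same way. Implied constants may depend on $W$ and on the Galois extension.

\section{Preliminaries}\label{sec:prelim}

The material of Sections~\ref{sec:ghosts} and~\ref{sec:branches} is essentially known; compare~\cite{Est,Kur} and~\cite[Chapter~5]{dSW}. We give proofs in the generality that we need.

\subsection{Ghosts}\label{sec:ghosts}
Let $W\neq1$ be a Frobenian polynomial. Let $\nu$ be the largest slope $a/b$ of a monomial $X^aY^b$ of $W$ with $b\geq1$. The \emph{ghost} $\widetilde W$ is the sum of the terms of $W$ with $a=\nu b$, including the constant term. For $\kappa\in R(G)$ put
\[
\det(1-T\kappa)=\exp\Big(-\sum_{k\geq1}(\psi^k\kappa)\,T^k/k\Big).
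\]
For a genuine character the coefficients are, up to sign, characters of exterior powers. Hence this series always lies in $1-\kappa T+T^2R(G)[[T]]$. Removing terms in order of increasing degree in $Y$, we obtain a formal factorization
\begin{equation}\label{eq:factor}
W=\prod_{b\geq1}\ \prod_{a\leq\nu b}\det(1-X^aY^b\kappa_{a,b}),\qquad \kappa_{a,b}\in R(G),
\end{equation}
with finitely many non-trivial factors for each $b$. The factors with $a=\nu b$ multiply to $\widetilde W$. The Euler product of a single factor is $L(bs-a,\kappa_{a,b})^{-1}$, with the ramified primes omitted.

\begin{lem}\label{lem:ghost}
Write $\widetilde W_g=\prod_{\omega\in\Omega_g}(1-\omega X^\nu Y)$, where $\Omega_g$ is a multiset in $\C^\times$. Suppose that $|\omega|\leq1$ for all $g$ and all $\omega\in\Omega_g$. Then only finitely many of the factors of~\eqref{eq:factor} with $a=\nu b$ are non-trivial. In particular, every $\omega$ is a root of unity, and $Z_{\widetilde W}$ is of Artin type.
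\end{lem}
\begin{proof}
Taking logarithms and applying M\"obius inversion gives
\[
b\,\kappa_{\nu b,b}(g)=\sum_{k\mid b}\mu(k)\sum_{\omega\in\Omega_{g^k}}\omega^{b/k}.
\]
The right-hand side is $o(b)$. A virtual character whose values all have modulus less than $1$ is zero, so $\kappa_{\nu b,b}=0$ for large $b$.
\end{proof}

Suppose that $\nu>\beta(W)$. Then $\widetilde W_g$ is the product of the binomials of slope $\nu$ in the cyclotomic factor of $W_g$. So Lemma~\ref{lem:ghost} applies, and $\widetilde W_g$ divides $W_g$ for every $g$. The power series $W/\widetilde W$ is therefore a Frobenian polynomial. It has the same invariant $\beta$ and a smaller value of $\sum_g\deg_YW_g$. Repeating this step, we reach either the polynomial $1$ or a polynomial with $\nu=\beta(W)$.

This proves the first assertion of Theorem~\ref{thm:frobenian}. Until the end of Section~\ref{sec:singular} we may assume that $\nu=\beta(W)=:\beta$. We put $w=s-\beta$.

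\subsection{Branches}\label{sec:branches}
Choose $n\in\N$ with $n\beta\in\Z$, and put $U=X^\beta Y$ and $v=X^{-1/n}$. Each $W_g$ is a polynomial in $U$ and $v$ that equals $1$ at $U=0$. By Puiseux's theorem, after replacing $n$ by a multiple, we have
\[
W_g=\prod_{\lambda\in\cB_g}\bigl(1-\lambda(v)U\bigr),
\]
where $\cB_g$ is a finite multiset of functions holomorphic near $v=0$. We call them \emph{branches}. The ghost is obtained by setting $v=0$. The factor of $Z_W$ at $p$ is obtained by setting $U=p^{-w}$ and $v=v_p:=p^{-1/n}$. We claim that
\begin{equation}\label{eq:branch}
\text{some branch $\lambda$ with $\lambda(0)\neq0$ is not a constant root of unity.}
\end{equation}
Indeed, some $W_g^\flat$ has a term of slope $\beta$, and hence a branch with $\lambda(0)\neq0$. Write $\beta=a/b$ in lowest terms. If this branch were a constant root of unity $\omega$, then the irreducible binomial $1-\omega^bX^aY^b$ would divide $W_g^\flat$, which is impossible.

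\begin{pro}\label{pro:classical}
The function $Z_W$ extends meromorphically to $\re w>0$. If some branch has $|\lambda(0)|>1$, then the line $\re w=0$ is a natural boundary.
\end{pro}
\begin{proof}
Let $M\in\N$ and divide $W_g$ by the factors of~\eqref{eq:factor} with $b<M$. These factors have no zeros or poles for $|U|<1$ and $|v|\leq1$. The quotient is $1+O_M(|U|^M)$ for $|U|\leq1/2$ and $|v|\leq 1$. Hence
\[
Z_W(s)=Z_M(s)\prod_{b<M}\prod_aL(bs-a,\kappa_{a,b})^{-1},
\]
where the Euler product $Z_M$ converges absolutely for $\re w>1/M$. This proves the first claim. Note that $Z_M$ vanishes at each zero of a local factor $W_p(p,p^{-s})$ in that half-plane.

Suppose that $\lambda\in\cB_g$ and $c=\log|\lambda(0)|>0$, and fix $t\in\R$. For large $p$ in the class of $g$, the local factor has zeros
\[
w_p=\frac{\log\lambda(v_p)+2\pi ik_p}{\log p},
\]
and we choose $k_p\in\Z$ so that $w_p\to it$. The real parts $\re w_p\sim c/\log p$ are eventually strictly decreasing. By Chebotarev's theorem, the number of distinct $w_p$ with $\re w_p>1/M$ grows exponentially with $M$.

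On the other hand, $L(bs-a,\kappa_{a,b})$ can have a zero or pole in $\re w>0$ only if $0\leq\beta b-a<1$. In a fixed bounded part of this half-plane, the zeros and poles of the $L$-functions with $b<M$ thus occupy $O(M^2\log M)$ points. So infinitely many $w_p$ are zeros of $Z_W$, and $Z_W$ is not meromorphic at $w=it$.
\end{proof}

\subsection{Dirichlet series over primes}
Let $Q$ exceed all ramified primes. For a class function $\chi$ set
\[
\Pi(x,\chi)=\sum_{p>Q}\chi(p)(\log p)\,p^{-x},\qquad
\Lambda(x,\chi)=\sum_{k\geq1}\Pi(kx,\psi^k\chi).
\]
Both are linear in $\chi$. If $\chi$ is a character, then $\Lambda(x,\chi)=-(L'/L)(x,\chi)$, with the primes $p\leq Q$ omitted. So $\Lambda(\cdot,\chi)$ is meromorphic on $\C$. Its poles are simple and lie in a closed discrete subset of $\{\re x\leq1\}$ that is independent of $\chi$. By M\"obius inversion,
\begin{equation}\label{eq:mobius}
\Pi(x,\chi)=\sum_{k\geq1}\mu(k)\Lambda(kx,\psi^k\chi).
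\end{equation}
Hence $\Pi(\cdot,\chi)$ is meromorphic on $\re x>0$, with simple poles that do not depend on $Q$. It decays exponentially as $\re x\to\infty$. If $\chi$ has mean zero on $G$, then it is holomorphic at $x=1$.

\begin{lem}\label{lem:poles}
Let $c_1,\dots,c_l$ be distinct positive real numbers with rational ratios, and let $\chi_1,\dots,\chi_l$ be class functions, not all zero. Then $S(x)=\sum_{j}\Pi(c_jx,\chi_j)$ has poles in $\re x>0$ arbitrarily close to $0$.
\end{lem}
\begin{proof}
After rescaling $x$ we may assume that all $c_j\in\N$ and that $\chi_1\neq0$. Then $S(x)=\sum a_mm^{-x}$, where $a_m=\chi_j(p)\log p$ if $m=p^{c_j}$ with $p>Q$, and $a_m=0$ otherwise.

We first show that $S$ has at least one pole in $\re x>0$. Suppose not, and fix $0<\sigma<1/(4c_1)$. By~\eqref{eq:mobius} and Brauer's theorem, on $\re x>\sigma/2$ the function $S$ differs by a bounded holomorphic function from a finite linear combination $S_0$ of functions $(L'/L)(kx,\xi)$, with $k\in\N$ and $\xi$ a Hecke character of finite order. For $\sigma\leq\re x\leq2$ and $t=\im x$ of large modulus, the usual partial fraction formula~\cite[Proposition~5.7]{IK} gives
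\[
S_0(x)=\sum_{|\im\rho-t|\leq1}\frac{\Res_\rho S_0}{x-\rho}+O(\log|t|),\qquad
\sum_{|\im\rho-t|\leq1}|\Res_\rho S_0|\ll\log|t|.
\]
By assumption every pole $\rho$ of $S_0$ has $\re\rho\leq\sigma/2$. Therefore $S(x)\ll\log(|t|+2)$ on $\re x\geq\sigma$.

Let $\re x=2\sigma$ and $N\geq2$. Moving the contour to $\re u=-\sigma$, we find that
\[
\sum_ma_me^{-m/N}m^{-x}=\frac1{2\pi i}\int_{\re u=2}S(x+u)\Gamma(u)N^u\,du\ll\log(|t|+2).
\]
Take the mean square over $0\leq t\leq N^3$, using the mean value theorem $\int_0^T|\sum b_mm^{-it}|^2dt=\sum|b_m|^2(T+O(m))$ of~\cite{MV}. This gives
\[
\sum_{m\leq N}|a_m|^2m^{-4\sigma}\ll(\log N)^2 .
\]
By Chebotarev's theorem the left-hand side is $\gg N^{1/c_1-4\sigma}$ for large $N$, a contradiction. So $S$ has a pole $x_0$ with $\re x_0>0$.

Now~\eqref{eq:mobius} gives
\[
\Res_xS=\sum_{j,k}\frac{\mu(k)}{kc_j}\Res_{kc_jx}\Lambda(\cdot,\psi^k\chi_j).
\]
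Let $\mathcal N$ be the set of real $y>0$ such that some $yc_jx_0$ is a pole of some $\Lambda(\cdot,\chi)$. It is finite. Let $\ell\equiv1 \pmod{|G|}$ be a prime larger than the elements of $\mathcal N$ and the denominators of its rational elements. At $x=x_0/\ell$, only those $k$ with $k/\ell\in\mathcal N$ contribute. They have the form $k=\ell k'$ with $k'\in\mathcal N\cap\N$, and then $\mu(k)=-\mu(k')$ and $\psi^k=\psi^{k'}$. Thus
\[
\Res_{x_0/\ell}S=-\ell^{-1}\Res_{x_0}S\neq0
\]
for infinitely many $\ell$.
\end{proof}

\section{The Mellin transform}\label{sec:mellin}

By Proposition~\ref{pro:classical} we may assume that every branch has $|\lambda(0)|\leq1$. By Lemma~\ref{lem:ghost}, each $\lambda(0)$ is then zero or a root of unity, and $Z_{\widetilde W}$ is meromorphic on $\C$. By~\eqref{eq:branch}, some branch with $\lambda(0)\neq0$ is not constant. In this section and the next we suppose, for a contradiction, that
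\begin{equation}\label{eq:assumption}
Z_W\text{ is meromorphic at }w=0 .
\end{equation}

\subsection{The logarithmic derivative}
Put $U=e^{-z}$. The logarithmic derivative of $W_g/\widetilde W_g$ with respect to $z$ is
\[
h_g(z,v)=\sum_{\lambda\in\cB_g}\left(\frac{\lambda(v)}{e^z-\lambda(v)}-\frac{\lambda(0)}{e^z-\lambda(0)}\right)=\sum_{j\geq1}H_j(z,g)\,v^j ,
\]
where the last expression is the Taylor expansion at $v=0$. Constant branches contribute nothing. We regard $H_j$ as a meromorphic function of $z\in\C$ with values in the space of class functions. Its poles lie among the solutions of the equations $e^z=\lambda(0)$, and so in a discrete subgroup of $2\pi i\Q$ that is independent of $j$. For $\re z>0$ we have
\[
H_j(z)=\sum_{m\geq1}t_{m,j}e^{-mz},
\]
where $t_{m,j}(g)$ is the coefficient of $v^j$ in $\sum_{\lambda\in\cB_g}\lambda(v)^m$. Cauchy's estimate on a circle of radius comparable to $1/m$ gives $t_{m,j}\ll_jm^j$. Set
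\[
h^*_g(z,v)=h_g(z,v)-\sum_{j=1}^nH_j(z,g)v^j .
\]

Let $\cB^1_g\subseteq\cB_g$ consist of the non-constant branches with $\lambda(0)=1$. For these write
\[
\log\lambda(v)=c_\lambda v^{k_\lambda}(1+O(v)),\qquad c_\lambda\neq0,\quad k_\lambda\geq1 .
\]
Fix an open ray $\cR=e^{i\varphi}\R_{>0}$, with $0<\varphi<\pi/4$, that contains no $c_\lambda$ and such that no $\Pi(\cdot,\chi)$ has a pole on $j/n+\cR$ for $1\leq j\leq n$. These conditions exclude only countably many $\varphi$.

\begin{lem}\label{lem:estimate}
Put $\delta(z)=\min(|z|,1)$. There is $v_0>0$ such that, for real $0<v\leq v_0$, the function $h_g(\cdot,v)$ has no pole on $\cR$, and
\[
h_g^*(z,v)\ll v^{n+1}\delta(z)^{-n-2}e^{-\re z}\qquad(z\in\cR).
\]
\end{lem}
\begin{proof}
On $\cR$ we have $|e^z-\lambda(0)|\geq e^{\re z}-1\gg\delta(z)e^{\re z}$. So there is $c>0$ such that $h_g(z,v)$ is holomorphic in $v$ and $\ll\delta(z)^{-1}e^{-\re z}$ on the complex disc $|v|\leq c\,\delta(z)$. Cauchy's estimates give $H_j(z)\ll_j\delta(z)^{-j-1}e^{-\re z}$, and they prove the claim when $v\leq c\,\delta(z)/2$.

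Suppose instead that $c\,\delta(z)/2<v\leq v_0$. If $v_0$ is small, then so is $|z|=\delta(z)$. Branches with $\lambda(0)\neq1$ contribute $O(1)$ to $h_g$. For $\lambda\in\cB_g^1$, the angle between $z$ and $\log\lambda(v)$ is bounded below, since $c_\lambda\notin\cR$. Hence $|e^z-\lambda(v)|\gg|z|$. Thus $h_g(z,v)\ll|z|^{-1}$, and
\[
h^*_g(z,v)\ll\sum_{j=0}^nv^j|z|^{-j-1}\ll v^{n+1}|z|^{-n-2}.\qedhere
\]
\end{proof}

We will shrink $v_0$ twice more. We always take $Q$ so large that $v_p\leq v_0$ for $p>Q$. Define
\[
f(w)=\sum_{p>Q}(\log p)\,h_p(w\log p,v_p).
\]
This is the logarithmic derivative of $Z_W/Z_{\widetilde W}$, with the primes $p\leq Q$ omitted. It is meromorphic on $\re w>0$. By~\eqref{eq:assumption} it has a \emph{convergent} expansion
\begin{equation}\label{eq:laurent}
f(w)=\sum_{r\geq-1}f_rw^r
\end{equation}
near $0$. For large $\re w$ we may rearrange the defining series as
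\begin{equation}\label{eq:split}
f(w)=\sum_{j=1}^n\sum_{m\geq1}\Pi\Big(\frac jn+mw,\,t_{m,j}\Big)+\sum_{p>Q}(\log p)\,h_p^*(w\log p,v_p).
\end{equation}
On any compact subset of $\re w>0$, both series converge uniformly once finitely many terms are omitted. For the second series this holds because $h_g^*(z,v)\ll v^{n+1}$ when $\re z\geq1$ and $v$ is small. So~\eqref{eq:split} holds throughout $\re w>0$. None of its terms has a pole on $\cR$.

\subsection{Computation of the transform}
We use the following elementary fact. Let $\phi$ be continuous on $\cR$ and decay exponentially along it, and suppose that $\phi(w)=\sum_{r\geq-1}\phi_rw^r$ near $0$. Then $\int_\cR\phi(w)w^{u-1}dw$ extends meromorphically to $u\in\C$. Its only possible poles are simple ones at $u=-r$, with residues $\phi_r$. To see this, integrate termwise over an initial segment of $\cR$. The fact applies to
\[
M(u)=\int_\cR f(w)w^{u-1}\,dw\qquad\text{and}\qquad
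M_j(u,\chi)=\int_\cR\Pi\Big(\frac jn+x,\chi\Big)x^{u-1}\,dx\quad(1\leq j\leq n).
\]
For $y\notin\cR\cup\{0\}$, we define $(-y)^u$ using the branch of $\log(-y)$ that is real for $y<0$.

\begin{lem}\label{lem:local}
If $v_0$ is small enough, then for $0<v\leq v_0$ and $\re u>1$ we have
\[
\int_\cR h_g(z,v)z^{u-1}dz=\Gamma(u)A_g(u,v)+\Gamma(u)\Gamma(1-u)\sum_{\lambda\in\cB_g^1}(-\log\lambda(v))^{u-1},
\]
where $\sin(\pi u)A_g(u,v)$ is holomorphic for $u\in\C$ and complex $|v|\leq2v_0$. If $\cB_g^1$ is empty, then $A_g$ itself is holomorphic there. Moreover, $A_g(u,v)=\sum_{j\geq1}\alpha_j(u,g)v^j$, where
\[
\alpha_j(u)=\sum_{m\geq1}t_{m,j}m^{-u}\qquad\text{for $1\leq j\leq n$ and $\re u>n+2$.}
\]
\end{lem}
\begin{proof}
For a complex number $\xi$ outside the spiral $\exp(\cR\cup\{0\})$, put
\[
\mathrm{Li}_u(\xi)=\frac1{\Gamma(u)}\int_\cR\frac{\xi}{e^z-\xi}\,z^{u-1}dz .
\]
By the argument above, this extends holomorphically in $(u,\xi)$ to all $u\in\C$. For $|\xi|<1$ it is the polylogarithm $\sum\xi^mm^{-u}$. The spiral meets the closed unit disc only at $1$. So a branch with $\lambda(0)\neq1$ contributes the holomorphic function $\mathrm{Li}_u(\lambda(v))-\mathrm{Li}_u(\lambda(0))$ to $A_g$.

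For $\lambda\in\cB^1_g$ we use the classical expansion~\cite[25.12.12]{NIST}
\[
\mathrm{Li}_u(e^y)=\Gamma(1-u)(-y)^{u-1}+\sum_{k\geq0}\zeta(u-k)\frac{y^k}{k!}\qquad(u\notin\N).
\]
It holds for small $y<0$, and hence for all small $y\notin\cR\cup\{0\}$. Take $y=\log\lambda(v)$. The term $-1/(e^z-1)$ in $h_g$ cancels the term $k=0$, and the terms with $k\geq1$ form the contribution to $A_g$. They have only simple poles, at integers $u$.

Finally let $\re u>n+2$. As $v\to0^+$, both $(-\log\lambda(v))^{u-1}$ and $\int_\cR h_g^*(z,v)z^{u-1}dz$ are $O(v^{n+1})$, the latter by Lemma~\ref{lem:estimate}. Since $\int_\cR H_j(z)z^{u-1}dz=\Gamma(u)\sum_mt_{m,j}m^{-u}$, this identifies the first $n$ Taylor coefficients of $A_g(u,\cdot)$.
\end{proof}

Now integrate~\eqref{eq:split} term by term against $w^{u-1}$. For $\re u>n+2$ this is justified by Lemma~\ref{lem:estimate} and the bound $t_{m,j}\ll m^j$. We obtain
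\begin{multline}\label{eq:mellin}
M(u)=\sum_{j=1}^nM_j(u,\alpha_j(u))+\Gamma(u)\sum_{p>Q}(\log p)^{1-u}\sum_{j>n}\alpha_j(u,p)v_p^j\\
+\Gamma(u)\Gamma(1-u)D(u-1),
\end{multline}
where
\[
D(u)=\sum_{p>Q}\ \sum_{\lambda\in\cB_p^1}\left(\frac{-\log\lambda(v_p)}{\log p}\right)^{u}.
\]
After multiplication by $\sin(\pi u)$, the sum over $j>n$ in~\eqref{eq:mellin} is $O(p^{-1-1/n})$, locally uniformly in $u\in\C$. So the first two terms on the right are meromorphic on $\C$. So is $M$, by~\eqref{eq:laurent}. It follows that \emph{$D$ extends meromorphically to $\C$}.

\section{The singularity at $\beta$}\label{sec:singular}

\subsection{Branches through $1$}
\begin{pro}\label{pro:one}
Under the assumption~\eqref{eq:assumption}, all the multisets $\cB_g^1$ are empty.
\end{pro}
\begin{proof}
Suppose not. Let $k$ be the least of the orders $k_\lambda$, over all $g$, and put $\rho=n/k$. For small $v>0$ we have $(-\log\lambda(v))^u=(-c_\lambda)^uv^{k_\lambda u}(1+O(v))$, locally uniformly in $u$. Hence the series $D(u)$ converges for $\re u>\rho$. Up to a function holomorphic at $\rho$, it equals
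\[
\sum_{p>Q}a(u,p)\,(p^{1/\rho}\log p)^{-u},\qquad\text{where}\quad
a(u,g)=\sum_{\lambda\in\cB_g^1,\ k_\lambda=k}(-c_\lambda)^u .
\]
If $\chi$ has mean zero, then
\[
\sum_{p>Q}\chi(p)(p^{1/\rho}\log p)^{-u}=\frac1{\Gamma(u+1)}\int_0^\infty\Pi(u/\rho+y,\chi)\,y^u\,dy
\]
is holomorphic at $u=\rho$, because $\Pi(\cdot,\chi)$ is holomorphic near $[1,\infty)$. Let $\bar a(u)$ be the mean of $a(u,\cdot)$ over $G$. It is entire, and it is not identically zero since $\bar a(0)>0$. As $D$ is meromorphic at $\rho$, so is
\[
D_0(u)=\sum_{p>Q}(p^{1/\rho}\log p)^{-u}.
\]
But $D_0$ is a general Dirichlet series with positive coefficients and abscissa of convergence $\rho$. By Landau's theorem it is singular at $\rho$. The singularity is not a pole, since $\sum_pp^{-1}(\log p)^{-\rho}$ converges. This is a contradiction.
\end{proof}

\subsection{The Borel transform}
By Proposition~\ref{pro:one}, each $h_g$ is holomorphic near $(z,v)=(0,0)$. Write $H_j(z)=\sum_{r\geq0}h_{r,j}z^r$, where the $h_{r,j}$ are class functions. After shrinking $v_0$, there is $\varrho>0$ such that
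\begin{equation}\label{eq:cauchy}
h_{r,j}\ll\varrho^{-r}(2v_0)^{-j},
\end{equation}
uniformly in $r$ and $j$. For $j\geq1$ define linear forms $\pi_{r,j}$ on class functions by the Laurent expansion
\[
\Pi\Big(\frac jn+x,\chi\Big)=\sum_{r\geq-1}\pi_{r,j}(\chi)\,x^r .
\]
If $j>n$ and $r\geq0$, then
\begin{equation}\label{eq:pi}
(-1)^rr!\,\pi_{r,j}(\chi)=\sum_{p>Q}\chi(p)(\log p)^{r+1}v_p^j .
\end{equation}

By Lemma~\ref{lem:local}, the residue of $\Gamma(u)A_g(u,v)$ at $u=-r$ is the coefficient of $z^r$ in $h_g(z,v)$. Hence $\alpha_j(-r)=(-1)^rr!\,h_{r,j}$ for all $j\geq 1$ and $r\geq0$. The last term of~\eqref{eq:mellin} is now absent. Taking residues at $u=-r$ there, and using~\eqref{eq:pi}, we obtain
\begin{equation}\label{eq:taylor}
\frac{f_r}{r!}=(-1)^r\sum_{j\geq1}\pi_{r,j}(h_{r,j})\qquad(r\geq0).
\end{equation}
Since~\eqref{eq:laurent} converges, the function
\[
B(\eta)=\sum_{r\geq0}\frac{f_r}{r!}(i\eta)^r
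\]
is entire.

Let $\mathcal P$ be the set of pairs $(j,\theta)$ such that $i\theta$ is a pole of $H_j$. Here $\theta\in2\pi\Q$ and $\theta\neq0$. The coefficient of $y^r$ in $(1-y)^{-k-1}$ is a polynomial of degree $k$ in $r$. So the principal part of $H_j$ at $i\theta$ has a Taylor series of the form
\begin{equation}\label{eq:principal}
\sum_{r\geq0}\Big(\sum_{k\geq0}r^k\chi_{j,\theta,k}\Big)\Big(\frac z{i\theta}\Big)^r ,
\end{equation}
with finitely many class functions $\chi_{j,\theta,k}$, not all zero.

\begin{lem}\label{lem:nonempty}
The set $\mathcal P$ contains a pair with $\theta>0$.
\end{lem}
\begin{proof}
Choose $g$ and a non-constant branch in $\cB_g$ whose value at $0$ is a root of unity $e^{i\theta}$, with $\theta>0$. Integrate around a small circle centered at $i\theta$. For small $v$ and every $k\geq1$ we get
\[
\frac1{2\pi i}\oint(z-i\theta)^kh_g(z,v)\,dz=\sum_{\lambda\in\cB_g,\ \lambda(0)=e^{i\theta}}\Big(\log\frac{\lambda(v)}{\lambda(0)}\Big)^k .
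\]
If every $H_j$ were holomorphic at $i\theta$, then all these power sums would vanish. Every branch in the sum would then be constant, contrary to our choice.
\end{proof}

\begin{lem}\label{lem:borel}
Let $T>0$. Every finite subset of $\mathcal P$ is contained in a finite subset $\mathcal P'\subseteq\mathcal P$ with the following property. Put
\[
S_k(\eta)=\sum_{(j,\theta)\in\mathcal P'}\Pi\Big(\frac jn-\frac\eta\theta,\ \chi_{j,\theta,k}\Big).
\]
Then the germ at $0$ of the finite sum $\sum_k(\eta\,d/d\eta)^kS_k(\eta)$ extends holomorphically to $0<|\eta|<T$.
\end{lem}
\begin{proof}
By~\eqref{eq:taylor}, $B$ is the coefficientwise sum of the power series
\[
B_j(\eta)=\sum_{r\geq0}\pi_{r,j}(h_{r,j})(-i\eta)^r .
\]
Choose $J>n(1+T/\varrho)$. By~\eqref{eq:cauchy} and~\eqref{eq:pi},
\[
\sum_{j>J}\sum_{r\geq0}|\pi_{r,j}(h_{r,j})|\,T^r\ll\sum_{p>Q}(\log p)\,p^{T/\varrho}\sum_{j>J}\Big(\frac{v_p}{2v_0}\Big)^j<\infty .
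\]
As $B$ is entire, $\sum_{j\leq J}B_j$ extends holomorphically to $|\eta|<T$.

Choose $\varrho'>0$ such that the forms $\pi_{r,j}$ with $j\leq J$ have norm $O(\varrho'^{-r})$, and choose $\Theta>T/\varrho'$. Let $\mathcal P'$ consist of the pairs with $j\leq J$ and $|\theta|\leq\Theta$. Both $J$ and $\Theta$ may be taken as large as we please. Subtract from $H_j$ its principal parts at the poles in $|z|\leq\Theta$. The remainder has Taylor coefficients $O(\Theta^{-r})$, so its contribution to $B_j$ converges for $|\eta|<T$. The principal part~\eqref{eq:principal} contributes
\[
\sum_k\sum_{r\geq0}r^k\pi_{r,j}(\chi_{j,\theta,k})\Big(-\frac\eta\theta\Big)^r .
\]
Up to a constant multiple of $1/\eta$, this is $\sum_k(\eta\,d/d\eta)^k\,\Pi(j/n-\eta/\theta,\chi_{j,\theta,k})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frobenian}]
It remains to contradict~\eqref{eq:assumption}. By Lemma~\ref{lem:nonempty}, and since the numbers $\theta$ lie in a discrete subgroup of $\R$, the minimum
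\[
\eta_*=\min\{j\theta/n:(j,\theta)\in\mathcal P,\ \theta>0\}
\]
exists. It is attained on a finite set $\mathcal P_*$ of pairs, and distinct pairs in $\mathcal P_*$ have distinct values of $\theta$. Apply Lemma~\ref{lem:borel} with $T=\eta_*+1$ and $\mathcal P'\supseteq\mathcal P_*$.

For small $\varepsilon>0$, all the arguments $j/n-\eta/\theta$ with $(j,\theta)\in\mathcal P'$ have positive real part on the strip $-\varepsilon<\re\eta<\eta_*$. So each $S_k$ is meromorphic on this strip, with simple poles. By the identity theorem, $\sum_k(\eta\,d/d\eta)^kS_k$ has no pole in the region
\[
\mathcal D=\{\eta:0<\re\eta<\eta_*,\ |\eta|<T\}.
\]
A simple pole of $S_k$ at a point $\eta\neq0$ gives a pole of $(\eta\,d/d\eta)^kS_k$ of order exactly $k+1$. Considering the largest $k$ for which $S_k$ has a pole at a given point, we see that no $S_k$ has a pole in $\mathcal D$.

Choose $k$ such that $\chi_{j,\theta,k}\neq0$ for some $(j,\theta)\in\mathcal P_*$, and put $x=\eta_*-\eta$. If $(j,\theta)\in\mathcal P'\setminus\mathcal P_*$, then $j/n-\eta_*/\theta>0$. The corresponding term of $S_k$ is thus meromorphic at $x=0$, and has no pole in some punctured neighborhood of that point. The remaining terms add up to
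\[
\sum_{(j,\theta)\in\mathcal P_*}\Pi(x/\theta,\ \chi_{j,\theta,k}).
\]
This function therefore has no poles with $\re x>0$ and $|x|$ small, which contradicts Lemma~\ref{lem:poles}.
\end{proof}

\section{Zeta functions of groups and Lie rings}\label{sec:groups}

\subsection{Euler products over number fields}
\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Applying~\eqref{eq:factor} with trivial Galois group, write $W=\prod(1-X^aY^b)^{\kappa_{a,b}}$ with $\kappa_{a,b}\in\Z$. If $W$ is cyclotomic, then the product is finite by Section~\ref{sec:ghosts}. This gives~(1).

In general, let $G$ be the Galois group of the normal closure of $K$, and let $\tau$ be the character of its action on the embeddings of $K$. Put $W^K=\prod\det(1-X^aY^b\tau)^{\kappa_{a,b}}$. This power series has coefficients in $R(G)$. If $g$ has cycle lengths $d_1,\dots,d_r$ on the embeddings, then $W^K_g=\prod_jW(X^{d_j},Y^{d_j})$. So $W^K$ is a Frobenian polynomial, and $Z_{W^K}$ agrees with $Z$ away from the ramified primes. We have $\beta(W_g^K)\leq\beta(W)$, with equality for $g=1$. Now~(2) follows from Theorem~\ref{thm:frobenian}.
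\end{proof}

\subsection{Finitely uniform zeta functions}
We show that finite uniformity forces the local factors to come from a Frobenian polynomial. The argument with Zariski closures of Galois images is in the style of~\cite{Serre}.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Each local factor $\zeta^\ast_{H,p}$ is rational in $p^{-s}$ by~\cite{GSS}, so we may ignore finitely many primes. By~\cite[\S4]{GSS} we may then take $H$ to be a Lie lattice. We claim that there are a product $C(X,Y)$ of binomials $1-X^aY^b$ with $b\geq1$, a monic polynomial $\Delta(X)$ whose coefficients are virtual Artin characters, and an integer $k_0$, such that for almost all $p$
\[
C(p,p^{-s})\,\zeta^\ast_{H,p}(s)=\sum_{k=0}^{k_0}c_k(p)p^{-ks},
\]
and each $\Delta_p(p)c_k(p)$ is a fixed integral linear combination of numbers of $\F_p$-points of schemes of finite type over $\Z$.

For $\ast\in\{\leq,\vartriangleleft\}$ this follows by clearing denominators in the explicit formula for cone integrals of du Sautoy and Grunewald~\cite[\S\S3, 5]{dSG1}. There $\Delta$ is a product of a power of $X$ and factors $X^a-1$.

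For $\ast=\wedge$, let $\mathbf G$ be the identity component of the algebraic automorphism group of $H\otimes\Q$. For almost all $p$, the local factor is the Haar integral of $|\det|_p^s$ over the integral matrices in $\mathbf G(\Q_p)$, where $\mathbf G(\Z_p)$ has measure $1$; see~\cite[Proposition~3.4]{GSS} and~\cite[Proposition~2.1 and Lemma~4.1]{dSL}. Take a resolution of the closure of $\mathbf G$ in the space of matrices that is an isomorphism over $\mathbf G$, and whose boundary has smooth components $E_j$ with normal crossings. Along $E_j$ the determinant has some order $b_j>0$, and the invariant top form has some order $-a_j-1$. Integrating over residue discs as in~\cite{Den} gives, for almost all $p$,
\[
|\mathbf G(\F_p)|\,\zeta^\wedge_{H,p}(s)=\sum_I|E_I^\circ(\F_p)|\prod_{j\in I}\frac{(p-1)p^{a_j-b_js}}{1-p^{a_j-b_js}} .
\]
Here $E_I^\circ$ consists of the points that lie on $E_j$ exactly for $j\in I$. By Steinberg's order formula~\cite[\S11]{St}, applied to the reductive quotient of $\mathbf G$, the number $|\mathbf G(\F_p)|$ is a monic polynomial in $p$ whose coefficients are values of virtual Artin characters. This proves the claim.

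Now we use finite uniformity. The product of $c_k(p)$ with a fixed power of $p$ is an integer. A rational function over $\Q$ with integer values at infinitely many integers is a polynomial. So there is a finite set $\mathcal S\subset\Q[X^{\pm1}]$ such that $c_k(p)\in\{P(p):P\in\mathcal S\}$ for all $k$ and almost all $p$.

Fix a prime $\ell$ and identify $\overline\Q_\ell$ with $\C$. By the Grothendieck trace formula, there is a virtual character $t_k$ of $\ell$-adic representations of $\Gal(\overline\Q/\Q)$ whose value at Frobenius is $\Delta_p(p)c_k(p)$ for almost all $p$. Let $\epsilon$ be the cyclotomic character, with value $p$ at Frobenius. Take the direct sum of $\epsilon$ and of the representations occurring in the $t_k$ and in $\Delta$. Let $\mathcal G$ be the Zariski closure of its image. The component group $G$ of $\mathcal G$ is the Galois group of a finite extension of $\Q$.

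By Chebotarev's theorem, the regular function $\prod_{P\in\mathcal S}(t_k-\Delta(\epsilon)P(\epsilon))$ vanishes on $\mathcal G$. Each component $g\in G$ is irreducible, so on it we have $t_k=\Delta_g(\epsilon)P_{k,g}(\epsilon)$ for some $P_{k,g}\in\mathcal S$. This Laurent polynomial is unique, since $\epsilon$ is not constant on any component. Hence $\Delta_gP_{k,g}=\sum_a\chi_{k,a}(g)X^a$ with class functions $\chi_{k,a}$, and
\[
t_k=\sum_a\chi_{k,a}\,\epsilon^a .
\]
The characters $\chi\epsilon^a$, with $\chi$ an irreducible character of $G$ and $a\in\Z$, are irreducible and distinct. Linear independence of irreducible characters gives $\chi_{k,a}\in R(G)$. Since $\Delta$ is monic, the coefficients of $g\mapsto P_{k,g}$ also lie in $R(G)$.

Thus $W_g=\sum_kP_{k,g}(X)Y^k$ defines a Frobenian polynomial, and for almost all $p$ we have $\zeta^\ast_{H,p}(s)=W_p(p,p^{-s})/C(p,p^{-s})$. The Euler product of $C$ is of Artin type, so Theorem~\ref{thm:frobenian} completes the proof.
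\end{proof}

\subsection{The higher Heisenberg Lie rings}
The invariant $\beta$ is easy to read off from explicit formulae. Let $\mathcal H_m$ be the Heisenberg Lie lattice of rank $2m+1$, and let $K$ have degree $d$. By~\cite[\S5.2]{BGS}, the numerator of $W_{\mathcal H_m,d}$ is
\[
N=\sum_{\sigma\in S_m}X^{-\ell(\sigma)}\prod_{j\in\mathrm{Des}(\sigma)}X^{2-\binom{j+1}2}T,\qquad T=X^{\binom{m+1}2+2md-2}Y^{m+1},
\]
where $\ell(\sigma)$ is the length and $\mathrm{Des}(\sigma)$ the descent set. For $m=1$ and $m=2$ we get $N=1$ and $N=1+T$. For $m\geq3$ we have $N\equiv1+T+X^{-1}T$ modulo $X^{-2}\Z[X^{-1},T]$, so no factor of the ghost $1+T$ divides $N$. Hence $\zeta^\wedge_{\mathcal H_m\otimes\cO_K}$ is meromorphic on $\C$ exactly when $m\leq2$. For $m\geq3$ its largest half-plane of meromorphy is
\[
\re s>\frac m2+\frac{2md-2}{m+1}.
\]
For every $K$, the boundary lies at distance $3/(m+1)$ from the abscissa of convergence found in~\cite{BGS}.

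In this example the argument with local zeros used in~\cite[Chapter~6]{dSW} shows that the whole line is singular. Indeed, the Euler product of $N/(1+T)$ converges absolutely on the half-plane. Its factors vanish at points with $T=-1+q_\p^{-1}+O(q_\p^{-2})$, and these accumulate everywhere on the boundary.

\subsection{A Lie lattice without functional equations}
Let $\cL$ be the lattice of Berman and Klopsch~\cite{BK}. By~\cite[\S5.7]{BGS}, the numerator of $W_{\cL,d}$ is $1+(2+X^{-1})T+2T^2$, where $T=X^{85+201d}Y^{102}$. Its ghost $1+2T+2T^2$ has reciprocal roots $-1\pm i$, of modulus greater than $1$. By Proposition~\ref{pro:classical}, the function $\zeta^\wedge_{\cL\otimes\cO_K}$ extends meromorphically to $\re s>(85+201d)/102$, and the edge of this half-plane is a natural boundary.

\end{document}
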